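\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_{\mathrm m}}
\newcommand{\cF}{{\mathcal F}}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[Local-Global Divisibility for Iterates]{Local-Global Divisibility for Iterates of Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field, and let $f\in K(X)$ have degree at least 2. We prove a dynamical analogue of the Grunwald-Wang theorem: there is a constant $n_0$ such that, for every $n\geq n_0$, all but finitely many points of $\bP^1(K)$ that are values of $f^n$ in almost all completions of $K$ are values of $f^{n-n_0}$ in $K$. Nothing is assumed about the monodromy or the critical orbits of $f$. We deduce a uniform version of the Hasse principle for periodic points, and a solution of Davenport's problem for the iterates of $f$ up to a bounded number of factors.
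\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a number field, $f\in K(X)$ a rational function of degree $d\geq2$, and $n$ a positive integer. We call a point $c\in\bP^1(K)$ \emph{divisible} by $f^n$ if $c\in f^n(\bP^1(K))$, and \emph{locally divisible} by $f^n$ if $c\in f^n(\bP^1(K_v))$ for a set of primes $v$ of density one. When $f=X^d$, the Grunwald-Wang theorem \cite{AT} shows that local divisibility by $f^n$ implies divisibility by $f^{n-1}$. Some loss is unavoidable: for $n\geq 3$ and $y\in\Q^*$, the number $2^{2^{n-1}}y^{2^n}$ is a $2^n$-th power in $\Q_p$ for every odd $p$, but not in $\Q$.

Dvornicich and Zannier \cite{DZ} posed the local-global divisibility problem for all commutative algebraic groups. The rational maps that come from such groups are the Latt\`es maps and the conjugates of $X^{\pm d}$ and of $\pm C_d$, with $C_d$ the Chebyshev polynomial. We call these maps \emph{special}. For any other $f$ there is no group law, and Galois cohomology is not available. Our main result treats every $f$:

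\begin{theorem}\label{main1}
Let $f\in K(X)$ have degree at least 2. There is an integer $n_0\geq 0$ with the following property. For every $n\geq n_0$, all but finitely many points of $\bP^1(K)$ that are locally divisible by $f^n$ are divisible by $f^{n-n_0}$. If $f$ is not special, then $n_0$ can be chosen independently of $K$.
\end{theorem}

For a general $f$, the only earlier results known to us fix $c$ and let $n$ tend to infinity. Following the local-global criterion of Silverman and Voloch \cite{SV}, it was proved by Benedetto, Ghioca, Hutz, Kurlberg, Scanlon and Tucker \cite{BGHKST} that a non-periodic point remains non-periodic modulo a set of primes of positive density. Towsley \cite{Tow} calls this the Hasse principle for periodic points, and extends it to global fields. These proofs start from an auxiliary prime attached to the orbit of $c$. Both the density and the level $n$ at which local divisibility fails therefore depend on $c$. We can make them depend only on a bound for the global divisibility of $c$, and here there are no exceptions:

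\begin{theorem}\label{main2}
Let $f$ be as in Theorem \ref{main1}, and let $m\geq1$. There is $n$ such that every point of $\bP^1(K)$ that is locally divisible by $f^n$ is divisible by $f^m$. Moreover, every $c\in\bP^1(K)$ that is not divisible by $f^m$ is non-periodic modulo all primes in a set of density at least $1/(d^n)!$.
\end{theorem}

A second consequence concerns Davenport's problem, which asks how far a polynomial or a rational function is determined by its value sets modulo primes. Fried \cite{Fri} and M\"uller \cite{Mul} study polynomials with few composition factors. K\"onig, Neftin and Rosenberg \cite{KNR} obtain local-to-global results for long compositions of polynomials with large monodromy groups. For iterates, no condition on the monodromy is needed:

\begin{theorem}\label{main3}
Let $f$ and $n_0$ be as in Theorem \ref{main1}, let $n\geq n_0$, and let $g\in K(X)$ be non-constant. Assume that the value set of $g$ modulo $v$ is contained in that of $f^n$ for a set of primes $v$ of density one. Then $g=f^{n-n_0}\circ h$ for some $h\in K(X)$.
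\end{theorem}

By Faltings' theorem, an infinite set of exceptions to Theorem \ref{main1} leads to a subgroup $H$ of the iterated monodromy group of $f$ that is cut out by curves of genus at most one, and in which every element fixes an $n$-th preimage. We have to show that all of $H$ fixes one preimage of nearly the same level. We do not classify these subgroups. Instead, we read the Riemann-Hurwitz formula as an inequality between Haar integrals, and we use it to show that $H$ contains a definite proportion of certain conjugacy classes.

Section \ref{sec:tree} sets up this inequality and proves a rigidity property of the components of the curves $f^n(x)=f^n(y)$. Section \ref{sec:flat} contains the group theory, and Section \ref{sec:arith} the arithmetic and some remaining questions. Here are our conventions. The $n$-th iterate of $f$ is $f^n$, the ramification index of a map $g$ at $x$ is $e_g(x)$, and the residue field at a prime $v$ is $k_v$. Value sets modulo $v$ are taken in $\bP^1(k_v)$. We fix an embedding $\bar K\subset\C$. Subgroups of profinite groups are always closed. A profinite group, and each of its cosets, carries its Haar probability measure, to which the phrase ``almost every'' refers. A subscript on a group denotes a stabilizer.

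\section{The Preimage Tree and Levin's Theorem}\label{sec:tree}

In this section and the next, $f\in\C(X)$ has degree $d\geq 2$ and is not special. Let $t$ be transcendental over $\C$, and let $T_n$ be the set of the $d^n$ solutions of $f^n(X)=t$ in an algebraic closure of $\C(t)$. The sets $T_n$ are the levels of a tree $T$ with root $t$, in which $f(w)$ is the parent of $w$. An \emph{end} is a sequence $\xi=(\xi_n)_{n\geq0}$ with $\xi_n\in T_n$ and $f(\xi_{n+1})=\xi_n$. The ends form a compact space $\partial T$. The profinite group
$$G=\Gal(\C(T)/\C(t))$$
is transitive on each $T_n$, hence on $\partial T$. Let $\mu$ be its Haar measure, and let $G(n)$ be the kernel of its action on $T_n$.

For a vertex $w$, let $T^w$ be the subtree of descendants of $w$. The isomorphism $\C(w)\to\C(t)$ sending $w$ to $t$ extends to an isomorphism $\C(T^w)\to\C(T)$, which identifies $T^w$ with $T$. Restriction to $T^w$ thus gives a surjection
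$$\pi_w\colon G_w\longrightarrow G,$$
well defined up to conjugation. The \emph{section} at $w$ of a subgroup $H$ is $H^w=\pi_w(H_w)$. We have $[G:H^w]\leq[G:H]$, and a section of a section is a section. If $H$ is normal, then $H^w$ is normal and depends only on the level $n$ of $w$. In that case we denote it by $H^{(n)}$.

Let $P$ be the union of the forward orbits of the critical values of $f$. The extension $\C(T)/\C(t)$ is unramified outside $P$. Since $f^n$ is injective on each infinite orbit, there is a constant $M$ such that
\begin{equation}\label{eq:M}
|f^{-n}(b)\cap P|\leq M\quad\text{for all $b\in\bP^1(\C)$ and $n\geq0$.}
\end{equation}
For each $b$, fix a place of $\C(T)$ above $t=b$ and a topological generator $\tau_b$ of its inertia group. If $\omega$ is a point of a set on which $G$ acts, let $\ell_b(\omega)\leq\infty$ be the length of its orbit under $\tau_b$.

\begin{definition}
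For a subgroup $S$ of $G$, put
$$\rho(S)=\sum_{b\in P}\int_G\left(1-\frac{1}{\ell_b(gS)}\right)d\mu(g).$$
We say that $S$ is flat if $\rho(S)\leq2$.
\end{definition}

If $S\subseteq S'$, then $\ell_b(gS)\geq\ell_b(gS')$ and so $\rho(S)\geq\rho(S')$. If $S$ is the intersection of a decreasing sequence of subgroups $S_n$, then $\rho(S)=\lim\rho(S_n)$ by monotone convergence. If $S$ is open and its fixed field has genus $g_S$, the Riemann-Hurwitz formula reads
\begin{equation}\label{eq:RH}
\rho(S)=2+\frac{2g_S-2}{[G:S]}.
\end{equation}
These three facts immediately give:

\begin{lemma}\label{rho}
Let $S$ be a subgroup of $G$.
\begin{itemize}
\item[(a)] If $S$ has infinite index, then $\rho(S)\geq2$.
\item[(b)] $S$ is flat if and only if every finite extension of $\C(t)$ in its fixed field has genus at most one. In particular, if $S$ is flat and fixes $w$, then $S^w$ is flat.
\item[(c)] $\rho(G_\xi)=2$ for every end $\xi$.
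\end{itemize}
\end{lemma}

We next describe the action of inertia on the ends.

\begin{lemma}\label{ends}
Let $b\in\bP^1(\C)$. For all but countably many ends $\xi$ with $\ell_b(\xi)<\infty$, there are $n\geq0$ and $x\in f^{-n}(b)\setminus P$ such that $\ell_b(\xi)=e_{f^n}(x)$ and $\tau_b^{\ell_b(\xi)}$ acts trivially on $T^{\xi_n}$. Conversely, for every such $n$ and $x$, we have $\ell_b=e_{f^n}(x)$ on a non-empty open set of ends.
\end{lemma}
\begin{proof}
Let $x_n\in f^{-n}(b)$ be the value of $\xi_n$ at the chosen place. The $\tau_b$-orbit of $\xi_n$ consists of the $e=e_{f^n}(x_n)$ vertices of $T_n$ with this value, and $\tau_b^e$ generates the inertia group over $\C(\xi_n)$. If $x_n\notin P$, then $\C(T^{\xi_n})/\C(\xi_n)$ is unramified at $x_n$. Hence $\tau_b^e$ is trivial on $T^{\xi_n}$, and $\ell_b=e$ at every end through $\xi_n$. By (\ref{eq:M}), for each $L$ there are at most $ML$ ends with $\ell_b(\xi)\leq L$ and $x_n\in P$ for all $n$.
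\end{proof}

Define
$$\nu(b)=\gcd\left\{e_{f^n}(x):\ n\geq0,\ x\in f^{-n}(b)\setminus P\right\}.$$
By (\ref{eq:M}), this set is empty exactly when $b$ is an exceptional point of $f$. We then put $\nu(b)=\infty$, and agree that every integer divides $\infty$. The function $\nu$ is a version of the maximal orbifold used by Pakovich \cite{Pak}.

\begin{lemma}\label{delta}
The number $\delta=2-\sum_b\left(1-1/\nu(b)\right)$ is positive.
\end{lemma}
\begin{proof}
By Lemma \ref{ends}, $\ell_b\geq\nu(b)$ at almost every end. So $\delta\geq 0$ by Lemma \ref{rho}(c). If $\delta=0$, then $\ell_b=\nu(b)$ almost everywhere for every $b$, and therefore $e_{f^n}(x)=\nu(b)$ for all $x\in f^{-n}(b)\setminus P$. The chain rule now gives $\nu(f(x))=e_f(x)\nu(x)$ at every non-exceptional point $x$. Also $\nu=1$ outside $P$. A map that admits such a function is special \cite[Theorem 4.1]{Mil}, contradiction.
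\end{proof}

For a finite Galois extension $E$ of $\C(t)$, let $m_b(E)$ be its ramification index over $b$. We call $E$ \emph{admissible} if $m_b(E)$ divides $\nu(b)$ for all $b$. By the Riemann-Hurwitz formula, an admissible extension has degree at most $2/\delta$. By Abhyankar's lemma, a compositum of admissible extensions is admissible. Hence $\C(T)$ contains a largest admissible extension. We let $U$ denote the corresponding open normal subgroup of $G$. By Lemma \ref{ends}, for every end $\xi$ we have
\begin{equation}\label{eq:U}
\ell_b(gU_\xi)=\ell_b(g\xi)\ \text{ for almost every $g$,}\quad\text{and so}\quad\rho(U_\xi)=2.
\end{equation}

Let $(f^n)^*E$ denote the extension $E(w)/\C(w)$, where $w\in T_n$, regarded as an extension of $\C(t)$ by sending $w$ to $t$. Its degree is at most that of $E$. If $f^n(x)=b$, then
\begin{equation}\label{eq:pull}
m_x((f^n)^*E)=\frac{m_b(E)}{\gcd(m_b(E),e_{f^n}(x))}.
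\end{equation}
It follows from (\ref{eq:pull}) and the chain rule that $(f^n)^*E$ is admissible whenever $E$ is.

Let $J$ be the Julia set of $f$, and $\mu_f$ the measure of maximal entropy. It is a probability measure with support $J$, it has continuous local potentials and no atoms, and $f^*\mu_f=d\mu_f$. We need the following theorem of Levin \cite{Lev}, for which it is essential that $f$ is not special.

\begin{theorem}[Levin]\label{Levin}
Let $B$ be a disc centered at a point of $J$. Consider a normal family of holomorphic maps $\sigma\colon B\to\bP^1(\C)$ with no constant limit function, such that every member satisfies $\sigma^{-1}(J)=J\cap B$ and $\sigma^*\mu_f=\mu_f|_B$. Then the family is finite.
\end{theorem}

We use it to prove a statement about preperiodic curves of the map $(f,f)$. The statement is in the spirit of the Medvedev-Scanlon description of periodic curves \cite{MS}, and Levin's theorem plays a similar role in \cite{GNY}.

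\begin{proposition}\label{pairs}
If $\xi\neq\xi'$ are ends, then $\rho(G_\xi\cap G_{\xi'})>2$.
\end{proposition}
\begin{proof}
Assume otherwise. Then all the fields $\C(\xi_n,\xi'_m)$ have genus at most one. Fix $m$. For large $n$, the degree $q=[\C(\xi_n,\xi'_m):\C(\xi_n)]$ does not depend on $n$. For these $n$, let $E_n$ be the Galois closure of this extension, regarded as an extension of $\C(t)$. Then $E_{n+j}=(f^j)^*E_n$, and $E_n$ has at most $2q$ branch points by Riemann-Hurwitz. We claim that $E_n$ is admissible. If not, then by (\ref{eq:pull}) some $E_{n+j}$ is ramified at a point $x\notin P$. But then $E_{n+j+i}$ is ramified at all the $d^i$ points of $f^{-i}(x)$, which is impossible when $d^i>2q$.

Since $P$ contains only finitely many periodic points, there is a repelling periodic point $a\notin P$, say of period $k$ and multiplier $\lambda$. Let $\Phi\colon\C\to\bP^1(\C)$ be its Poincar\'e function. Thus $\Phi(0)=a$, the map $\Phi$ is injective near $0$, and $\Phi(\lambda z)=f^k(\Phi(z))$. For $z\neq0$ and large $i$, the points $x_i=\Phi(z/\lambda^i)$ are distinct, and $e_\Phi(z)=e_{f^{ki}}(x_i)$. These points form a backward orbit, so only finitely many of them lie in $P$. Therefore $\nu(\Phi(z))$ is finite and divides $e_\Phi(z)$. This also holds at $z=0$, since $\nu(a)=1$.

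Take $n=m+ki$ large. As $\C$ is simply connected and $E_n$ is admissible, the map $z\mapsto\Phi(z/\lambda^i)$ lifts to the curve with function field $E_n$. The function $\xi_m=f^{ki}(\xi_n)$ pulls back to $\Phi$ under this lift. Let $\Psi_m$ be the pull-back of $\xi'_m$. Then $(\Phi,\Psi_m)$ takes its values in the irreducible curve $Y_m\subset(\bP^1)^2$ with generic point $(\xi_m,\xi'_m)$.

Let $B$ be a small disc centered at $a$, with $\mu_f(B)<1$, on which the local inverse of $\Phi$ is defined. It does not depend on $m$. Put $\sigma_m=\Psi_m\circ\Phi^{-1}$ on $B$. Then $f^m\circ\sigma_m=f^m$, so $\sigma_m^{-1}(J)=J\cap B$ and $\sigma_m^*\mu_f=\mu_f|_B$. If $r$ is the last index with $\xi_r=\xi'_r$ and $m\geq r$, then $Y_m$ reaches the diagonal after exactly $m-r$ steps of $(f,f)$. Hence the maps $\sigma_m$ with $m\geq r$ are distinct.

Because $\mu_f$ has continuous potentials, its pull-backs converge weakly when holomorphic maps converge locally uniformly. So no limit of the $\sigma_m$ is constant. If the family were not normal, Zalcman's lemma \cite{Zal} would give a non-constant limit $\psi\colon\C\to\bP^1(\C)$ of rescalings of the $\sigma_m$, and $\psi^*\mu_f$ would have mass at most $\mu_f(B)<1$. This is impossible, since $\psi$ omits at most two points. We have thus contradicted Theorem \ref{Levin}.
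\end{proof}

\section{Fixed Vertices of Flat Subgroups}\label{sec:flat}

\subsection{The Main Geometric Result}
A permutation group can have a fixed point for each element without having a common fixed point. This is the reason why local divisibility does not imply divisibility. For flat subgroups of $G$, the phenomenon is confined to a bounded number of levels:

\begin{theorem}\label{geom}
There are integers $n_1$ and $s$, depending only on $f$, such that the following hold for every flat subgroup $H$ of $G$.
\begin{itemize}
\item[(a)] If $n\geq n_1$ and every element of $H$ fixes a vertex of $T_n$, then $H$ fixes a vertex of $T_{n-n_1}$.
\item[(b)] If $n\geq s$, then all the vertices of $T_n$ fixed by $H$ have the same ancestor in $T_{n-s}$.
\end{itemize}
\end{theorem}

\subsection{Preliminaries on Locally Normal Subgroups}
A subgroup of $G$ is \emph{locally normal} if its normalizer is open. Sections and finite intersections of locally normal subgroups are locally normal. Our first two lemmas say that deep sections are large.

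\begin{lemma}\label{open}
For every $D$ there is $j(D)$ such that $W^w\supseteq U$ whenever $[G:W]\leq D$ and $w$ has level at least $j(D)$.
\end{lemma}
\begin{proof}
There is $L\geq 1$ such that, for every non-exceptional $b$, the gcd defining $\nu(b)$ is already attained on the levels $n\leq L$. Indeed, fix $n$ with $d^n>M$. If $b$ is not a critical value of $f^n$, then by (\ref{eq:M}) some $x\in f^{-n}(b)\setminus P$ has $e_{f^n}(x)=1$. Only finitely many $b$ remain.

After replacing $W$ by its normal core and $D$ by $D!$, we may assume $W$ is normal. Let $E_j$ be the fixed field of $W^{(j)}$. Then $E_{j+1}=f^*E_j\cap\C(T)$, so the degrees of the $E_j$ do not increase. Hence for some $i\leq DL$, the fields $E_i,\ldots,E_{i+L}$ have the same degree, and $E_{i+n}=(f^n)^*E_i$ for $0\leq n\leq L$. These fields are unramified outside $P$. By (\ref{eq:pull}), $m_b(E_i)$ divides $e_{f^n}(x)$ for all $n\leq L$ and $x\in f^{-n}(b)\setminus P$. So $E_i$ is admissible, and then so is $E_j$ for every $j\geq i$.
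\end{proof}

\begin{lemma}\label{dense}
Let $N$ be locally normal with finitely many orbits on $\partial T$, and let $q\geq0$. Then $N^wG(q)\supseteq U$ for all vertices $w$ of sufficiently large level.
\end{lemma}
\begin{proof}
Let $r$ be the number of orbits and $W$ the normalizer of $N$. For $w\in T_n$, put $S=\pi_w^{-1}(G(q))$. The fibers of $G/S\to T_n$ have $[G:G(q)]$ elements, so $N$ has at most $r[G:G(q)]$ orbits on $G/S$. The group $W$ permutes these orbits. Let $W'$ be the kernel of this action. Its index in $G$ is bounded independently of $w$, and $W'\subseteq NS$. Since $S\subseteq G_w$, we get $W'_w\subseteq N_wS$, hence $(W')^w\subseteq N^wG(q)$. Now apply Lemma \ref{open} to $W'$.
\end{proof}

\begin{lemma}\label{dichotomy}
Let $N$ be locally normal and let $\xi$ be an end. Then either $N$ fixes $\xi$, or $N\xi$ is open in $\partial T$.
\end{lemma}
\begin{proof}
Assume $N\xi$ is not open. We first show that it is finite. By Lemma \ref{open}, there is a vertex $w$ on $\xi$ such that $U$ normalizes $N^w$. Let $\eta$ be the end that corresponds to $\xi$ under the identification of $T^w$ with $T$. Put $N'=N^w\cap U$ and $S=N'U_\eta$. The orbit $S\eta=N'\eta$ is not open, so $S$ has infinite index and $\rho(S)\geq2$. Since $S\supseteq U_\eta$, it follows from (\ref{eq:U}) that
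$$\ell_b(gS)=\ell_b(gU_\eta)=\ell_b(g\eta)$$
for every $b$ and almost every $g$. For $x\in N'$ we have $gxS=gS$, hence $\ell_b(gx\eta)=\ell_b(g\eta)$ for almost every $g$. Therefore $\rho(G_\eta\cap G_{x\eta})=\rho(G_\eta)=2$, and $x\eta=\eta$ by Proposition \ref{pairs}. As $N'$ has finite index in $N^w$, the orbit $N\xi$ is finite.

Now choose $k$ such that $G(k)$ normalizes $N$ and $N\cap G(k)$ fixes $\xi$. Let $h\in N$. For $g\in G(k)$, the commutator $h^{-1}g^{-1}hg$ lies in $N\cap G(k)$, so $hg\xi=gh\xi$. In particular, $G(k)\cap G_{\xi_n}$ fixes $h\xi_n$ for every $n$. The curve in $(\bP^1)^2$ with generic point $(\xi_n,h\xi_n)$ therefore has degree at most $[G:G(k)]$ over the first factor. It has the same degree over the second factor, so its genus is bounded independently of $n$. By (\ref{eq:RH}), $\rho(G_\xi\cap G_{h\xi})=2$. Proposition \ref{pairs} gives $h\xi=\xi$.
\end{proof}

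The \emph{rigid stabilizer} $R(w)$ of a vertex $w$ is the group of elements of $G$ that fix every end not passing through $w$. It is normal in $G_w$.

\begin{lemma}\label{rigid}
For every vertex $w$, the group $\pi_w(R(w))$ is normal in $G$, depends only on the level of $w$, and has finitely many orbits on $\partial T$.
\end{lemma}
\begin{proof}
Only the last assertion needs a proof. Fix an end $\xi$ through $w$. By Lemma \ref{dichotomy} and compactness, it suffices to show that $R(w)$ moves $\xi$. For a vertex $u$, let $Z(u)$ be the group of elements acting trivially on $T^u$. It is normal in $G_u$.

Let $\xi'\neq\xi$. Since $\rho(G_\xi\cap G_{\xi'})>\rho(G_{\xi'})$, there are $b$, an integer $j$, and a set of $g$ of positive measure such that $\ell_b(g\xi')=j$ and $\tau_b^j$ moves $g\xi$. By Lemma \ref{ends}, for almost every such $g$ the element $g^{-1}\tau_b^jg$ lies in $Z(u)$ for some vertex $u$ on $\xi'$. So this $Z(u)$ moves $\xi$. By compactness, there are vertices $u_1,\ldots,u_l$ such that every $Z(u_i)$ moves $\xi$, and every end not through $w$ passes through some $u_i$. Then $\bigcap_i Z(u_i)\subseteq R(w)$.

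It remains to show that if locally normal subgroups $N$ and $N'$ both move $\xi$, then so does $N\cap N'$. Assume it does not. The orbits $N\xi$ and $N'\xi$ are open, and they stay open when the groups are replaced by open subgroups. So we may assume $N$ and $N'$ are normal subgroups of some $G(k)$. Then $N\cap N'$ contains $[N,N']$ and fixes $G(k)\xi$ pointwise. Choose a vertex $u$ on $\xi$ such that all ends through $u$ lie in $N\xi\cap N'\xi$. The sections $N^u$ and $(N')^u$ are locally normal and transitive on $\partial T$, and they commute. Applying Lemma \ref{dense} to both, we get $[U,U]\subseteq G(q)$ for every $q$. Thus $U$ is abelian, and $U_\xi$ fixes every end of the infinite set $U\xi$. This contradicts (\ref{eq:U}) and Proposition \ref{pairs}.
\end{proof}

\subsection{The Proportion of Elements with a Fixed Vertex}
Let $\cF_q$ be the set of elements of $G$ that fix a vertex of $T_q$. It is a union of cosets of $G(q)$. The sets $\cF_q$ decrease to the set $\cF$ of elements that fix an end. For a subgroup $Q$, let $p(Q)$ be the measure of $\cF\cap Q$ in $Q$. This is the fixed-point proportion studied by Jones \cite{Jon} and, using self-similarity, by Fari\~na-Asategui and Radi \cite{FR}. We only need it to vanish on an open subgroup.

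\begin{lemma}\label{V}
There is an open normal subgroup $V$ of $G$ such that $p(V^{(n)})=0$ for every $n\geq0$.
\end{lemma}
\begin{proof}
Let $y_n(g)$ be the number of vertices of $T_n$ that lie on an end fixed by $g$. Then $y_0$ is the characteristic function of $\cF$, and $y_0\leq y_1\leq\cdots$. For every subgroup $Q$,
\begin{equation}\label{eq:mean}
\int_Qy_n=\sum_{w\in T_n}\frac{p(Q^w)}{|Qw|}.
\end{equation}
For $Q=G$, the right side equals $p(G)$ for all $n$. Hence $y_n=y_0$ almost everywhere on $G$, and therefore on each $G(k)$. Now (\ref{eq:mean}) gives
\begin{equation}\label{eq:pGk}
p(G(k))=r_{k,n}\,p(G(k)^{(n)}),
\end{equation}
where $r_{k,n}$ is the number of orbits of $G(k)$ on $T_n$. In particular, $p(G(k)^{(n)})\leq d^{-k}$ for $n\geq k$.

Only finitely many subgroups contain $U$. Choose $k$ such that $d^{-k}$ is smaller than every non-zero value that $p$ takes on them. By Lemma \ref{open}, $p(G(k)^{(n)})=0$ for large $n$. By (\ref{eq:pGk}), the same holds for all $n$, and we take $V=G(k)$.
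\end{proof}

We fix such a $V$. The next lemma is a uniform statement for cosets of subgroups that need not be open.

\begin{lemma}\label{estimate}
Let $N$ be a normal subgroup of $G$ with finitely many orbits on $\partial T$. Let $I\geq1$ and $\epsilon>0$. There is $n_2$ with the following property. Let $Q$ be a subgroup with $[N:N\cap Q]\leq I$, and let $\sigma Q$ be a coset contained in $V^{(i)}$ for some $i\geq0$. Then the proportion of elements of $\sigma Q$ that lie in $\cF_{n_2}$ is less than $\epsilon$.
\end{lemma}
\begin{proof}
Let $r$ be the number of orbits of $N$. Choose $q$ such that $G(q)\subseteq U$ and
$$\mu(\cF_q\cap V')<\frac{\epsilon\,\mu(U)}{rI^2}$$
for each of the finitely many groups $V'\supseteq U$ with $p(V')=0$. By Lemmas \ref{open} and \ref{dense}, there is $n$ such that $N^{(n)}G(q)\supseteq U$, and $V^{(i+n)}\supseteq U$ for all $i\geq 0$. Put $n_2=n+q$.

Let $w\in T_n$. The elements of $\sigma Q$ that fix $w$, if there are any, form a coset of $Q_w$ and have proportion $1/|Qw|$. Their images under $\pi_w$ form a coset $\sigma'Q^w\subseteq V^{(i+n)}$. The proportion of $\sigma'Q^w$ lying in $\cF_q$ equals that of $\sigma'Q^wG(q)$. The latter set is contained in $V^{(i+n)}$, and it has measure at least $\mu(N^{(n)}G(q))/I\geq\mu(U)/I$. So this proportion is less than $\epsilon/(rI)$. Finally, $\sum_{w\in T_n}1/|Qw|$ is the number of orbits of $Q$ on $T_n$, which is at most $rI$. Summing over $w$ gives the lemma.
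\end{proof}

\subsection{Proof of Theorem \ref{geom}}
The commutators in Step 2 come from the theory of branch groups. Their use with a set of conjugates of positive measure is modeled on Zheng's work on invariant random subgroups \cite{Zhe}.

\textbf{Step 1:} we choose $s$ and prove part (b). Call two vertices of the same level \emph{separated} if they have different ancestors in $T_1$. The pairs of ends $(\xi,\xi')$ with $\xi_1\neq\xi'_1$ form a compact set. The conditions $\rho(G_{\xi_n}\cap G_{\xi'_n})>2$ define an increasing sequence of open subsets, and these cover it by Proposition \ref{pairs}. Hence there are $s\geq1$ and $\epsilon_0>0$ such that
\begin{equation}\label{eq:s}
\rho(G_w\cap G_{w'})\geq2+\epsilon_0\quad\text{for all separated $w,w'\in T_s$.}
\end{equation}
Suppose $H$ fixes two vertices of $T_n$ with different ancestors in $T_{n-s}$, and let $u$ be their last common ancestor. Then $H^u$ is flat and fixes two separated vertices of $T_s$. This contradicts (\ref{eq:s}) and proves (b).

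\textbf{Step 2:} we find many elements of small support in a flat subgroup. Let $\Delta$ be the set of critical values of $f^s$, and put $I=\lceil 2|\Delta|d^{2s}/\epsilon_0\rceil$. Given a flat subgroup $H$, we say that $w\in T_s$ is \emph{mobile} for $H$ if there is $u\in Hw$, $u\neq w$, such that the projection of $H\cap(R(w)\times R(u))$ to $R(w)$ has index at most $I$. We claim that of two separated vertices $w,w'\in T_s$, at least one is mobile.

Put $S=G_w\cap G_{w'}$. Only the points of $\Delta$ contribute to $\rho(S)$. By (\ref{eq:s}) and the flatness of $H$,
$$\sum_{b\in\Delta}\int_G\left(\frac1{\ell_b(gH)}-\frac1{\ell_b(gS)}\right)d\mu(g)\geq\epsilon_0.$$
So for some $b$, we have $\ell_b(gH)<\ell_b(gS)\leq d^{2s}$ on a set of measure at least $\epsilon_0/|\Delta|$. For $g$ in this set and $j=\ell_b(gH)$, the element $g^{-1}\tau_b^jg$ lies in $H$ and moves $w$ or $w'$. After possibly exchanging $w$ and $w'$, we obtain a power $\tau$ of $\tau_b$ such that the set
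$$\Omega=\{g\in G:\ g^{-1}\tau g\in H\setminus G_w\}$$
has measure at least $1/I$. By Fubini's theorem, there is $g\in\Omega$ such that the set of $x\in R(w)$ with $gx\in\Omega$ has measure at least $1/I$ in $R(w)$. Put $h=g^{-1}\tau g$ and $u=h^{-1}w\neq w$. For each such $x$, both $h$ and $x^{-1}hx$ belong to $H$. Hence
$$(h^{-1}x^{-1}h)\,x\in H\cap(R(u)\times R(w)).$$
The projection of this group to $R(w)$ has measure at least $1/I$, so $w$ is mobile. This proves the claim.

The set of vertices that are not mobile is stable under $H$. If it is non-empty, the claim shows that its elements have a common ancestor in $T_1$, and this ancestor is fixed by $H$.

\textbf{Step 3:} we prove part (a). Let $N=\pi_w(R(w))$ for $w\in T_s$. By Lemma \ref{rigid}, we may apply Lemma \ref{estimate} to $N$, with $I[G:V]$ in place of $I$ and with $\epsilon=d^{-s}$. Put $n_1=s+n_2$.

We define a path $w_0,w_1,\ldots$ of vertices fixed by $H$, starting at the root. Given $w_j$, the group $H^{w_j}$ is flat. If every vertex of $T_s$ is mobile for $H^{w_j}$, we stop. Otherwise, let $w_{j+1}$ be the child of $w_j$ that is the common ancestor of the vertices that are not mobile. If the path reaches level $n-n_1$, we are done. Assume then that it stops at a level $k<n-n_1$. We will construct $h_k,h_{k-1},\ldots,h_0\in H\cap V$ such that $h_j$ fixes no vertex of $T_n$ descending from $w_j$. The element $h_0$ will contradict the hypothesis of (a).

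Put $h_{k+1}=1$, and assume $h_{j+1}$ is given. Let $\Sigma$ be the set of vertices of level $j+s$ that descend from $w_j$ but not from $w_{j+1}$. Let $Q$ be the group of elements of $H\cap V$ that fix $\Sigma$ pointwise and act trivially on $T^{w_{j+1}}$. When $j=k$, the conditions involving $w_{j+1}$ are omitted.

Let $w\in\Sigma$. Then $w$ is mobile for $H^{w_j}$. The corresponding vertex $u$ also lies in $\Sigma$, because $H$ preserves $\Sigma$. Let $Q'$ be the group of all $h\in H$ with $\pi_{w_j}(h)\in R(w)\times R(u)$, where $w$ and $u$ are viewed in $T_s$. Then $\pi_w(Q')$ has index at most $I$ in $N$, and $Q'\cap V\subseteq Q$. Therefore
$$[N:N\cap Q^w]\leq I[G:V].$$
If $h_{j+1}$ moves $w$, then so does every element of $h_{j+1}Q$. If it fixes $w$, then $\pi_w(h_{j+1}Q)$ is a coset of $Q^w$ contained in $V^{(j+s)}$, and Lemma \ref{estimate} applies. In both cases, the proportion of elements of $h_{j+1}Q$ that fix a descendant of $w$ of level $j+n_1$ is less than $d^{-s}$.

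Since $|\Sigma|\leq d^s$ and $j+n_1\leq n$, some $h_j\in h_{j+1}Q$ fixes no vertex of $T_n$ descending from $\Sigma$. If $j<k$, it agrees with $h_{j+1}$ on $T^{w_{j+1}}$. So $h_j$ has the required property, and Theorem \ref{geom} is proved.

\section{The Dynamical Grunwald-Wang Theorem}\label{sec:arith}

\subsection{Reduction to Galois Groups}
We return to a number field $K$ and an arbitrary $f\in K(X)$ of degree $d\geq2$.

\begin{lemma}\label{Cheb}
For $c\in\bP^1(K)$ and $n\geq0$, the following are equivalent:
\begin{itemize}
\item[(a)] $c$ is locally divisible by $f^n$.
\item[(b)] The reduction of $c$ lies in $f^n(\bP^1(k_v))$ for a set of primes $v$ of density one.
\item[(c)] Every element of $\Gal(\bar K/K)$ fixes a point of $f^{-n}(c)$.
\end{itemize}
If they fail, then the reduction of $c$ lies outside $f^n(\bP^1(k_v))$ for a set of primes of density at least $1/(d^n)!$.
\end{lemma}
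\begin{proof}
Outside a finite set of primes $v$, reduction is a bijection from $f^{-n}(c)$ onto the corresponding fiber over $\bar k_v$. This fiber then has a point over $k_v$, and $f^{-n}(c)$ has a point over $K_v$, exactly when the Frobenius element has a fixed point in $f^{-n}(c)$. Apply the Chebotarev density theorem to the field $K(f^{-n}(c))$, whose degree is at most $(d^n)!$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
The value of $n_0$ is specified in Steps 1 and 2 below. Assume that, for some $n\geq n_0$, there are distinct $c_1,c_2,\ldots\in K$ that are locally divisible by $f^n$ and not divisible by $f^{n-n_0}$. As in \cite{RR}, it is convenient to treat the whole sequence as a single point.

Let $K^\star$ be the ultrapower of $K$ with respect to a non-principal ultrafilter on the positive integers, and let $t\in K^\star$ be the class of $(c_i)$. The field $K$ is algebraically closed in $K^\star$, and $t\notin K$. So $t$ is transcendental over $K$, and the absolute Galois group $\Gamma$ of $K^\star$ maps onto $\Gal(\bar K/K)$. The group $\Gamma$ acts on the preimage tree $T$ of $t$.

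The splitting field of a polynomial of given degree, together with its automorphisms, can be described by a bounded number of elements of the ground field. Hence condition (c) of Lemma \ref{Cheb} is a first order property of $c$. By \L o\'s's theorem, we have:
\begin{equation}\label{eq:star}
\text{every element of $\Gamma$ fixes a vertex of $T_n$, but $\Gamma$ fixes no vertex of $T_{n-n_0}$.}
\end{equation}

\textbf{Step 1:} assume $f$ is not special. We take $n_0=n_1+s$, with $n_1$ and $s$ as in Theorem \ref{geom}. This number does not depend on $K$. Extension of constants identifies $\Gal(\bar K(T)/\bar K(t))$ with the group $G$ of Section \ref{sec:tree}, and it preserves the genus of each intermediate field. Let $\Gamma_0$ be the kernel of $\Gamma\to\Gal(\bar K/K)$, and let $H$ be its image in $G$.

We show that $H$ is flat. Let $\bar K(t,y)$ be a finite extension of $\bar K(t)$ fixed by $H$. Then $y\in K^\star K'$ for some finite extension $K'$ of $K$. We may assume that the plane curve with generic point $(t,y)$ is defined over $K'$. Since $K^\star K'$ is the ultrapower of $K'$ and $t\notin K'$, this curve has infinitely many points over $K'$. By Faltings' theorem \cite{Fal}, its genus is at most one, as required.

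By (\ref{eq:star}) and Theorem \ref{geom}, the set of vertices of $T_{n-n_1}$ fixed by $H$ is non-empty, and its elements have a common ancestor in $T_{n-n_0}$. Since $\Gamma_0$ is normal, $\Gamma$ preserves this set and therefore fixes the ancestor. This contradicts (\ref{eq:star}).

\textbf{Step 2:} assume $f$ is special. Here we use a central homothety, as is usual in Kummer theory. By \cite{Mil}, we have the following data over $\bar K$: a group $A$ which is $\Gm$ or an elliptic curve, a map $\theta\colon A\to\bP^1$ whose fibers are the orbits of a finite group of automorphisms of $A$, and a map $\phi\colon A\to A$ such that $\theta\circ\phi=f\circ\theta$. The map $\phi$ is an isogeny $\alpha$ of degree $d$ followed by a translation. We write $A$ additively.

Let $K'$ be a finite Galois extension of $K$ over which these data and the points of $A[d]$ are defined. For each prime $\ell$ dividing $d$, the image of $\Gal(\bar K/K')$ on the $\ell$-adic Tate module of $A$ is a pro-$\ell$ group that contains an open subgroup of the scalars. This is clear for $\Gm$, and see \cite{Bog} for elliptic curves. The joint image is the product of these groups. So some element of $\Gal(\bar K/K')$ acts on all torsion points of $d$-power order as multiplication by an integer $a_0>1$. Put $D=([K':K]\deg\theta)!$ and $a=a_0^D$. Choose $k$ such that
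$$A[a-1]\cap\ker\alpha^j\subseteq\ker\alpha^k\quad\text{for all $j$,}$$
and take $n_0=2k$. This number depends only on $f$ and $K$.

Choose a point $z$ of $A$ with $\theta(z)=t$. The map $\theta\colon\phi^{-j}(z)\to T_j$ is injective. Indeed, if $z'$ and $\zeta z'$ both lie in $\phi^{-j}(z)$ for an automorphism $\zeta\neq1$, then $\alpha^j(\zeta-1)z'=0$, and $t$ would be algebraic. Both sets have $d^j$ elements, so we may identify them.

Let $\Gamma'$ be the normal core in $\Gamma$ of the subgroup fixing $K'$ and $z$. Its index divides $D$. Hence some $\gamma\in\Gamma'$ acts on every $\ker\alpha^j$ as multiplication by $a$. Two points of $\phi^{-j}(z)$ fixed by $\gamma$ differ by an element of $A[a-1]\cap\ker\alpha^j$. Therefore:
\begin{equation}\label{eq:gamma}
\text{for $j\geq k$, the vertices of $T_j$ fixed by $\gamma$ have the same ancestor in $T_{j-k}$.}
\end{equation}

The group $\Gamma'$ acts by affine maps on $\phi^{-n}(z)$, which is a torsor under $\ker\alpha^n$. The commutator of $\gamma$ with any element of $\Gamma'$ acts as a translation. It has a fixed point by (\ref{eq:star}), so it acts trivially. Thus $\Gamma'$ preserves the set of vertices of $T_n$ fixed by $\gamma$, which is non-empty. By (\ref{eq:gamma}), $\Gamma'$ fixes a vertex $w\in T_{n-k}$. Since $\Gamma'$ is normal, every vertex of $\Gamma w$ is fixed by $\Gamma'$, and in particular by $\gamma$. Applying (\ref{eq:gamma}) again, we see that $\Gamma$ fixes the ancestor of $w$ in $T_{n-2k}$. This contradicts (\ref{eq:star}), and Theorem \ref{main1} is proved.

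\subsection{Proof of Theorem \ref{main2}}
By Theorem \ref{main1}, the set $F$ of points that are locally divisible by $f^{m+n_0}$ but not divisible by $f^m$ is finite. Let $c\in F$. Then $c$ is not periodic, because a periodic point is divisible by every iterate.

We now use the result of \cite{BGHKST} recalled in the introduction: there is a prime $v$ of good reduction modulo which $c$ is not periodic. For $n>|k_v|$, every point of $f^n(\bP^1(k_v))$ is periodic, so no point of $f^{-n}(c)$ reduces into $\bP^1(k_v)$. A lift of the Frobenius at $v$ therefore fixes no point of $f^{-n}(c)$. By Lemma \ref{Cheb}, $c$ is not locally divisible by $f^n$.

Choose $n\geq m+n_0$ large enough for all $c\in F$. This gives the first assertion. The second follows from the last statement of Lemma \ref{Cheb}, since a point outside $f^n(\bP^1(k_v))$ is not periodic.

\subsection{Proof of Theorem \ref{main3}}
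By Lemma \ref{Cheb}, the point $g(y)$ is locally divisible by $f^n$ for every $y\in K$. By Theorem \ref{main1}, the equation $f^{n-n_0}(X)=g(y)$ has a solution in $K$ for all but finitely many $y\in K$. By Hilbert's irreducibility theorem, the equation $f^{n-n_0}(X)=g(Y)$ has a solution $X=h(Y)$ in $K(Y)$.

\subsection{Remaining Questions}
For each $n$, the finite exceptional set in Theorem \ref{main1} comes from Faltings' theorem, and we have no bound for the heights of its elements. For this reason the integer $n$ in Theorem \ref{main2} is not effective. We have not proved the following common strengthening of the two theorems, which does hold for $f=X^d$.

\begin{question}
Is there $n_0$, depending on $f$ and $K$, for which Theorem \ref{main1} holds with no exceptions?
\end{question}

Our argument is also specific to dimension one, since it rests on the theorems of Faltings and Levin.

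\begin{question}
Does Theorem \ref{main2} hold for endomorphisms of $\bP^N$ of degree at least 2?
\end{question}

\end{document}
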